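\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\An}{\mathcal A_n}
\newcommand{\Hb}{\mathrm{Hilb}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sR}{\mathsf R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sI}{\mathsf I}
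\newcommand{\sV}{\mathsf V}
\newcommand{\st}{\mathsf t}
\newcommand{\bq}{\mathbf q}

\begin{document}

\title{Quantum cohomology of the Hilbert scheme of points\\ on an arbitrary projective surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a formula for the two-point genus $0$ Gromov--Witten invariants of $\Hb_m(S)$ for every smooth projective surface $S$, every $m$ and every curve class, equivariantly for any torus acting on $S$. The same formula gives the invariants with any number of insertions, and hence the whole quantum cohomology ring, with no nondegeneracy hypothesis. In each degree it is a finite expression in classical integrals over Hilbert schemes and Seiberg--Witten invariants of $S$. The proof rests on a degeneration argument for quasimap wall-crossing. As an application, we evaluate the first nonpunctual quantum correction for minimal surfaces of general type with $p_g>0$.
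\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $S$ be a smooth complex surface and let $\Hb_m(S)$ be its Hilbert scheme of $m$ points. For projective $S$, the classical cohomology ring of $\Hb_m(S)$ is determined by the ring $H^*(S)$ and the canonical class $K$ \cite{LQW,LQW2}. The quantum deformation of this ring has been computed only for special surfaces. Maulik and Oblomkov \cite{MO} found the operator $\Theta$ of equivariant two-point invariants when $S$ is the resolution $\An$ of a type $A$ singularity. This gives quantum multiplication by divisors, and they deduced the rest of the genus $0$ theory from a nondegeneracy conjecture.

Here we remove the restrictions on the surface and on the number of insertions. For any smooth projective $S$ we write down an explicit operator $\sV$ on the cohomology of $\Hb_m(S)$. Its coefficients are integrals of Chern classes over products of Hilbert schemes of points and spaces of divisors on $S$. Theorem \ref{main} extracts from $\sV$, by a residue, the two-point operator at every point of the big quantum cohomology. There is no assumption on $K$, $p_g$ or $b_1$. Thus irrational ruled surfaces, Enriques surfaces and surfaces of general type are included. The surfaces $\An$ enter through their toric compactifications.

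For $\An$ the formula is less compact than that of \cite{MO}, which sums all degrees in closed form. Ours is finite in each degree. One consequence is that the Seiberg--Witten invariants are the only information about $S$, beyond $H^*(S)$ and $K$, that enters the quantum cohomology of $\Hb_m(S)$.

\subsection{Relation to other work}

The case of $\CC^2$ is due to Okounkov and Pandharipande \cite{OP}. Together with \cite{MO}, it was extended to quiver varieties in \cite{MOk}. Among projective surfaces, Graber \cite{Gr} treated $\Hb_2(\PP^2)$, and Li and Li \cite{LL} treated the classes contracted by the Hilbert--Chow morphism. Hu, Li and Qin \cite{HLQ} proved vanishing results for $p_g>0$ and made calculations for $m=2$. Oberdieck and Pixton \cite{ObP} found the divisor operators for fiber classes on elliptic surfaces. They state the determination of the quantum ring for general $S$ as their Problem 1.

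The closest earlier work is that of Nesterov \cite{Ne}. For $b_1(S)=0$, he compares stable maps to $\Hb_m(S)$ with sheaves on $S\times C$, using Zhou's wall-crossing by entangled tails \cite{Zh}. He evaluates the correction terms for del Pezzo surfaces. When $b_1(S)=0$, the case $\gamma=0$ of our Propositions \ref{wall} and \ref{loc} is essentially his wall-crossing formula. In general that case does not determine $\Theta$: the correction terms move the base point in big quantum cohomology, and the cohomology need not be generated by divisors.

We therefore allow arbitrary tautological insertions $\gamma$, following the idea of big $I$-functions \cite{CFK}. We prove the required wall-crossing for all $S$ directly, by a degeneration which does not use entangled tails. It is a one-wall variant of the idea behind Woodward's adiabatic limit theorem \cite{Wo}. The fixed loci which appear are the nested Hilbert schemes of \cite{GSY}, and we use the formula of Gholampour and Thomas \cite{GT} for their virtual classes. The last step is the Birkhoff factorization of Coates and Givental \cite{CG}.

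\section{Statement of theorems}

Let $S$ be a smooth connected projective surface with an action of a torus $T$, possibly trivial. Fix $m\ge1$ and put
$$X=\Hb_m(S),\qquad H=H_T^*(X,\QQ).$$
Then $H$ is free over $H_T^*(\mathrm{pt})$, and the Poincar\'e pairing $(\,,\,)$ is perfect. Formal coordinates dual to odd classes are odd, and we suppress the Koszul signs. General results on virtual classes are used in their $T$-equivariant form.

\subsection{Quantum cohomology}

The \emph{class} of a genus $0$ stable map to $X$ is the pair $\alpha=(\beta,k)$. Here $\beta\in H^2(S,\ZZ)$ is the class of the cycle swept out in $S$, and $k$ is the degree of the tautological bundle $\cO^{[m]}$. Write $\bq^\alpha=s^\beta q^k$. For a formal point $\tau$ of $H$, define the operator $\Theta(\tau)$ by
$$(\Theta(\tau)a,b)=\sum_{\alpha,n}\frac{\bq^\alpha}{n!}\,
\langle a,b,\tau,\dots,\tau\rangle^X_{0,n+2,\alpha}.$$
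Unstable terms are zero. The two-point operator is $\Theta=\Theta(0)$. Quantum multiplication by $a$ is $\partial_a\Theta(\tau)$, and $\Theta(\tau)$ determines all primary genus $0$ invariants. By the string equation, $\Theta(\tau)1=\tau$.

\subsection{Tautological classes and divisors}

Let $\cI$ be the universal ideal sheaf on $S\times X$. The classes $\int_S\ch_j(\cI)\,\eta$, for $\eta\in H_T^*(S)$, generate the algebra $H$. This is proved in \cite{LQW}, and the equivariant case follows by the graded Nakayama lemma. Fix a basis of $H$ and an expression for each basis element as a polynomial in these classes. For $a\in H$ and a $K$-theory class $\cE$ on $S\times Y$, substituting $\cE$ for $\cI$ gives a class $a(\cE)$ on $Y$, linear in $a$.

For $K$-theory classes $F,G$ on $S\times Y$, let $\sR(F,G)$ be the class on $Y$ of $R\mathrm{Hom}(F,G)$ taken along $S$. For a class $F$ on $Y$, put
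$$e_u(F)=\sum_{k\ge0}c_k(F)\,u^{\operatorname{rk}F-k}.$$

Let $\Div_\beta$ be the scheme of effective divisors of class $\beta$, with universal divisor $\cD$. It has a virtual class of dimension $\beta(\beta-K)/2$ \cite{DKO}. By the \emph{Seiberg--Witten invariants} of $\beta$ we mean the integrals over $[\Div_\beta]^{\vir}$ of monomials in the K\"unneth components of $c_1(\cO(\cD))$. They agree with the gauge-theoretic invariants \cite{DKO,CK}. For example, if $p_g=b_1=0$ and $\beta$ is effective, the nonequivariant virtual class is that of a linear subspace of $|\beta|$.

\subsection{Operator formulas}

A \emph{type} is a sequence $\sigma=(n_0,\dots,n_r;\beta_1,\dots,\beta_r)$ with $r\ge0$, $n_i\ge0$, $n_r=m$, and each $\beta_i$ effective or zero. If $\beta_i=0$, we require $n_{i-1}\ge n_i$, with strict inequality for $i=r$. Put
$$Y_\sigma=\prod_{i=0}^r\Hb_{n_i}(S)\times\prod_{i=1}^r\Div_{\beta_i},$$
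and let $p:Y_\sigma\to X$ be the projection to $\Hb_{n_r}(S)$. From the universal ideals $\cI_i$ and divisors $\cD_i$, form the $K$-theory classes
$$I_i=\cI_i(-\cD_{i+1}-\dots-\cD_r),\qquad G_i=I_i-I_{i-1},\qquad
\cE_\sigma=\sum_{i=0}^rG_i\,\st^{-i}.$$
Here $I_{-1}=0$, and $\st$ is the standard character of an auxiliary $\CC^*$, with $c_1(\st)=z$. Define
\begin{align}
[\sigma]&=\prod_{i=1}^r c_{n_{i-1}+n_i}\Big(\sR(\cO,\cO(\cD_i))-\sR(I_{i-1},I_i)\Big)
\cap\Big(\prod_i[\Hb_{n_i}(S)]\times\prod_i[\Div_{\beta_i}]^{\vir}\Big),\label{cycle}\\
N_\sigma&=\prod_{0\le i<j\le r}
\frac{\prod_{l=1}^{j-i}e_{lz}\big(\sR(G_j,G_i)\big)}
{\prod_{l=1}^{j-i-1}e_{-lz}\big(\sR(G_i,G_j)\big)}.\label{normal}
\end{align}
The Chern classes in \eqref{cycle} are the kernels of the Carlsson--Okounkov vertex operators \cite{CO}. The class of $\sigma$ is
\begin{equation}\label{degree}
\alpha(\sigma)=\sum_{i=0}^{r-1}\Big(b_i,\ n_i-m-\tfrac12b_i(b_i+K)\Big),
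\qquad b_i=\beta_{i+1}+\dots+\beta_r.
\end{equation}
There are finitely many types of each class (Section \ref{defs}).

For a formal point $\gamma$ of $H$, define an operator $\sV$ on $H$ by
\begin{equation}\label{vertex}
\sV a=\sum_\sigma\bq^{\alpha(\sigma)}\,
p_*\Big(a(\cE_\sigma)\,e^{\gamma(\cE_\sigma)/z}\,N_\sigma\cap[\sigma]\Big).
\end{equation}
The term with $r=0$ is $e^{\gamma/z}a$. All expressions are expanded in $z^{-1}$. We write $[\ ]_-$ and $[\ ]_+$ for the negative and nonnegative powers of $z$, and $\Res$ for the coefficient of $z^{-1}$. With $\sA=\sV-\mathrm{Id}$, put
\begin{equation}\label{Omega}
\Omega(\gamma)=\Res\Big(\sA-[\sA]_-\sA+\big[[\sA]_-\sA\big]_-\sA-\cdots\Big).
\end{equation}
Finitely many terms contribute to each monomial in $\gamma$ and $\bq$.

\begin{theorem}\label{main}
For every smooth projective surface $S$ and every $m$,
$$\Theta(\tau)=\Omega(\gamma),\qquad\text{where}\quad\tau=\Omega(\gamma)1.$$
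The change of variables $\gamma\mapsto\tau$ is invertible. In particular, the two-point operator is $\Theta=\Omega(\gamma_0)$, where $\gamma_0$ is the limit of the iteration $\gamma\mapsto\gamma-\Omega(\gamma)1$ started at $0$. Each coefficient of the iteration stabilizes after finitely many steps.
\end{theorem}

To recover the setting of \cite{MO}, let $S$ be a smooth toric compactification of $\An$, and let $\beta$ be a combination of the exceptional curves. Every curve of class $\beta$ is supported on them. Hence a stable map of class $(\beta,k)$ which meets $\Hb_m(\An)$ stays inside it. The corresponding matrix entries between fixed points of $\Hb_m(\An)$ are the invariants of \cite{MO}.

\begin{cor}\label{inv}
Let $T$ be trivial. Suppose an isomorphism $H^*(S,\ZZ)\cong H^*(S',\ZZ)$ of graded rings preserves the orientation, the canonical class and the Seiberg--Witten invariants. Then it induces isomorphisms of the big quantum cohomology rings of $\Hb_m(S)$ and $\Hb_m(S')$ for all $m$.
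\end{cor}

\subsection{Surfaces of general type}

Write $\omega$ for the canonical bundle and $\chi=\chi(\cO_S)$.

\begin{cor}\label{gentype}
Let $S$ be minimal of general type, with $p_g>0$ and $T$ trivial.
\begin{enumerate}
\item[(i)] Only types with all $\beta_i\in\{0,K\}$ contribute to \eqref{vertex}, and each factor $\Div_K$ may be replaced by a point of weight $(-1)^\chi$. If $b_1(S)=0$, the big quantum cohomology of $X$ depends only on $m$, $K^2$ and $\chi$.
\item[(ii)] The coefficient of $s^Kq^k$ in $\Theta$ vanishes for $k<-m-K^2$. For $k=-m-K^2$ it is the operator $a\mapsto\Gamma(a)-\Gamma(1)\cup a$, where
$$\Gamma(a)=(-1)^\chi\,c_m(\omega^{[m]})\,
\Res\frac{z^{K^2}\,a\big(\omega^{-1}+(\cI-\omega^{-1})\st^{-1}\big)}
{e_z\big(((\omega^2)^{[m]})^\vee\big)}.$$
\item[(iii)] If $K^2=2m-3$, the virtual number of rational curves of class $(K,-m-K^2)$ in $X$ is
$$\frac{(-1)^\chi}{m}\binom{2m-2}{m-1}.$$
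\end{enumerate}
\end{cor}

The case $m=2$ of (iii) agrees with the calculation in \cite{HLQ}. Up to sign, the number in (iii) is Castelnuovo's count of pencils of degree $m$ on a curve of genus $2m-2$, which is the genus of the canonical curve.

\subsection{Overview of proof}

A stable map to $X$ is a subscheme of $S\times C$ flat over $C$. In Section 3 we allow flatness to fail at points of length at most $d$, and obtain proper moduli spaces $\cQ^d$. In Section 4 we degenerate $\cQ^d$ to a union of spaces built from $\cQ^{d-1}$ and a space of tails. Localization on the space of tails produces the terms of \eqref{vertex}. In Section 5 we sum over $d$ and show that these terms form a generating function of descendent invariants of $X$. The theorem and its corollaries follow in Section 6.

\section{Preliminary lemmas}

\subsection{Definitions}\label{defs}

Let $C$ be a prestable curve of genus $0$ with $n\ge1$ markings. A \emph{quasimap} from $C$ is a one-dimensional subscheme $Z\subset S\times C$ which is finite and flat of degree $m$ over $C$, except over finitely many smooth unmarked points. These are its \emph{base points}. Its class is $(\beta,\chi(\cO_Z)-m)$, where $\beta$ is the image of $[Z]$ in $S$. Quasimaps form an open substack of the relative Hilbert scheme over the stack of prestable curves. Each marking gives an evaluation map to $X$.

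Away from the base points, $Z$ defines a map to $X$. It extends to $f^{\reg}:C\to X$, with associated subscheme $Z^{\reg}\subset Z$. Let $F_x$ be the part of $I_{Z^{\reg}}/I_Z$ over a base point $x$. The class of $x$ consists of the class in $S$ of the cycle of $F_x$, together with $\chi(F_x)$. The class of $Z$ is the sum of the classes of $f^{\reg}$ and of the base points.

Filter $F_x$ by powers of a uniformizer at $x$. Each graded piece is a torsion quotient of the ideal $f^{\reg}(x)$. The class of a nonzero such quotient is
\begin{equation}\label{gens}
\big(b,\ n'-m-\tfrac12b(b+K)\big),
\end{equation}
where either $b\ne0$ is effective and $n'\ge0$, or $b=0$ and $n'>m$. Our series in $\bq$ are supported on the monoid generated by the classes \eqref{gens} and the classes of stable maps.

Fix an ample line bundle $L$ on $S$. We prove identities one coefficient at a time, so we may assume $L\cdot\beta$ is bounded. Choose a large integer $N$ and define the \emph{length}
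$$\ell(\beta,k)=k+N\,L\cdot\beta.$$
There are finitely many effective classes $b$ of bounded degree, and $\det(L^N)^{[m]}$ is ample for large $N$. So we may choose $N$ such that $\ell$ is positive on all nonzero classes under consideration. It follows that each class has finitely many decompositions and arises from finitely many types.

A \emph{tail} of $C$ is a connected subcurve without markings which meets the rest of $C$ in one node. For $d\ge0$, a quasimap is \emph{$d$-stable} if
\begin{itemize}
\item every base point has length at most $d$,
\item every tail has length greater than $d$,
\item every component of length $0$ has at least three special points.
\end{itemize}
Let $\cQ^d_n(\alpha)$ be the stack of such quasimaps. When $n=1$ we always assume $\ell(\alpha)>d$. For $d=0$ this is the space of stable maps.

\subsection{Virtual classes}

The ideal $\cI_Z$ of a family of quasimaps is flat over the universal curve $\pi$. Near a base point this follows from the fiberwise criterion, since an ideal has no torsion. So $\cI_Z$ is perfect. Let $\mathcal T$ be the complex on the universal curve obtained by pushing $R\mathcal Hom(\cI_Z,\cI_Z)_0[1]$ forward along $S$.

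The Donaldson--Thomas obstruction theory of $S\times C$ is a perfect obstruction theory relative to the stack of curves, with virtual tangent complex $R\pi_*\mathcal T$ \cite{LW}, \cite[\S3.9]{MPT}. Its construction uses only that $C$ is nodal and that $Z$ is flat over the nodes. Away from base points, $\mathcal T$ is the pullback of $T_X$. In particular, we get the usual theory for stable maps. The normalization sequence gives the usual gluing rule at a node, by pullback along the diagonal of $X$.

On any space of quasimaps put
$$\kappa=\pi_*\,\gamma(\cI_Z).$$
This class commutes with base change and is additive when a curve is cut at nodes.

\subsection{Limits}

We need an explicit form of the standard properness argument for quasimaps \cite{CFKM,Ne}. Let $R$ be a discrete valuation ring with fraction field $\mathbb K$. Finite extensions are made without comment. Consider a quasimap from $\PP^1_{\mathbb K}$ with first marking $\infty$.

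A closed disc $\{|x-b|\le|a|\}$ defines a model of $\PP^1$ over $R$, with coordinate $(x-b)/a$. Prestable models of $(\PP^1,\infty)$ correspond to finite nonempty sets of closed discs which contain, with any two members, the smallest disc containing both. The chosen discs are the components of the special fiber. Every other closed disc, and every $\mathbb K$-point, specializes to a point of the special fiber. The smooth points other than $\infty$ correspond to those maximal open subdiscs of chosen discs which contain no chosen disc. The node joining $B'\subset B$ has equation $uv=\delta$, where $|\delta|$ is the ratio of the radii.

An \emph{atom} is either a base point over $\mathbb K$, or a closed disc on whose component the limit of $f^{\reg}$ is nonconstant. Its \emph{weight} is the length of that base point or of that map. By stable reduction there are finitely many atoms.

\begin{lem}\label{extend}
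The quasimap extends over a marked prestable model if and only if no atom specializes to a node or a marking. The extension is unique. The length of a base point $y$ of the special fiber is the total weight of the atoms specializing to $y$.
\end{lem}

\begin{proof}
The only extension flat over $R$ is the closure of $Z$. It is finite and flat near $y$ exactly when no base point specializes to $y$ and $f^{\reg}$ is regular at $y$. The model is normal, so the second condition says that the stable reduction has no nonconstant component over $y$. This proves the first two statements.

Suppose $f^{\reg}$ is regular at $y$. Then $I_{Z^{\reg}}/I_Z$ is flat over $R$ near $y$ and commutes with restriction to the special fiber, which gives the last statement. In general, insert a tree of components over $y$ so that $f^{\reg}$ becomes regular there and base points specialize to smooth points. The two special fibers have the same class and agree away from $y$. So the length of $y$ is the length of the inserted tree.
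\end{proof}

\begin{lem}\label{proper}
$\cQ^d_n(\alpha)$ is a proper Deligne--Mumford stack.
\end{lem}

\begin{proof}
The number of components is bounded, and stability is open by Lemma \ref{extend}. So the stack has finite type. A component with two special points carries a nonconstant map or a base point. A component with one special point carries a nonconstant map or two base points. Hence automorphism groups are finite.

For the valuative criterion, cut the generic curve at its nodes and mark their preimages. On each piece, the first marking is the one nearest to the original first marking. A tail of a limit which contains one of the cut nodes contains the limit of a generic tail, so it has length greater than $d$. We may therefore treat the pieces separately, and assume the generic curve is $\PP^1$.

Call a closed disc \emph{essential} if it is an atom, or if at least two of its maximal open subdiscs contain an atom or a marking. Call it \emph{heavy} if it contains a marking, or atoms of total weight greater than $d$. The essential discs give the stable reduction of $f^{\reg}$ with its base points marked. Keeping only the heavy ones contracts the maximal tails of length at most $d$. By Lemma \ref{extend} the result is $d$-stable.

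Conversely, take any $d$-stable model. Its discs are heavy, by the condition on tails. If one were not essential, its component would have either a base point of length greater than $d$, or length $0$ and two special points. Finally, suppose a heavy essential disc is missing, and specializes to $y$. If $y$ is a node or marking, then an atom or a further marking specializes to $y$. Otherwise $y$ has length greater than $d$. Both are impossible, so the model is unique.
\end{proof}

For insertions $a_i(\psi)\in H[\psi]$, define
$$\langle a_1,\dots,a_n\rangle^{d}_\alpha=
\int_{[\cQ^d_n(\alpha)]^{\vir}}e^{\kappa}\prod_i\ev_i^*a_i(\psi_i).$$
These are power series in $\gamma$. Brackets with superscript $X$ denote ordinary descendent invariants, without $e^\kappa$.

\section{Geometric calculations}

\subsection{The space of tails}

For $\alpha\ne0$, let $P(\alpha)$ be the stack of quasimaps of class $\alpha$ from a smooth one-pointed curve $(C,x)$, together with a covector $w\in T_x^*C$. We require $w\ne0$ if there is a base point of length $\ell(\alpha)$.

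\begin{lem}\label{tailproper}
$P(\alpha)$ is a proper Deligne--Mumford stack.
\end{lem}

\begin{proof}
The locus $w=0$ is $\cQ_1^{\ell(\alpha)-1}(\alpha)$, all of whose curves are irreducible. If $w\ne0$, an automorphism is a translation, and no nontrivial translation preserves a quasimap of nonzero class.

Over $\mathbb K$, put the marking at $\infty$ and write $w=c\,d(1/x)$. Let $\rho$ be the radius of the smallest disc containing all atoms, with $\rho=0$ if the only atom is a base point. A smooth model is given by one disc containing all atoms, say of radius $\varrho\ge\rho$. The covector extends exactly when $\varrho\ge|c|$, and has nonzero limit exactly when $\varrho=|c|$. The limit has a base point of length $\ell(\alpha)$ exactly when $\varrho>\rho$. So the unique stable limit has $\varrho=\max(\rho,|c|)$. This is positive by stability over $\mathbb K$.
\end{proof}

The stack of triples $(C,x,w)$ is smooth, so $P(\alpha)$ has a virtual class. Let $\CC^*$ scale the covector, so that $w$ is an invariant section of $T_x^*C\otimes\st^{-1}$. Put
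$$\mu_\alpha(z)=\ev_*\big(e^\kappa\cap[P(\alpha)]^{\vir}\big).$$
By properness, each coefficient of this series in $\gamma$ lies in $H[z]$.

\subsection{Crossing a wall}

\begin{prop}\label{wall}
Let $d\ge1$, and assume $\ell(\alpha)>d$ if $n=1$. Then
$$\langle a_1,\dots,a_n\rangle^d_\alpha=
\sum_{r\ge0}\frac1{r!}\sum
\big\langle a_1,\dots,a_n,\mu_{\alpha_1}(-\psi),\dots,\mu_{\alpha_r}(-\psi)\big\rangle^{d-1}_{\alpha_0}.$$
The inner sum is over $\alpha=\alpha_0+\dots+\alpha_r$ with $\ell(\alpha_i)=d$ for $i\ge1$.
\end{prop}

\begin{proof}
We construct a proper family over $\mathbb A^1$ whose general and special fibers give the two sides.

\smallskip\noindent\emph{Step 1: the curves.}
Let $\fM$ be the stack of $n$-pointed prestable curves of genus $0$ with a nonnegative integer weight on each component, of total weight $\ell(\alpha)$. We require that every tail have weight at least $d$, and that every component of weight $0$ have at least three special points. Weights add when nodes are smoothed. Thus $\fM$ is \'etale over the stack of prestable curves, and is smooth of finite type.

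Call a tail \emph{critical} if its weight is exactly $d$. An end component of such a tail carries all its weight, so a critical tail is irreducible. The nodes of critical tails define a normal crossings divisor $\Delta\subset\fM$. On a smooth chart, let $\delta_1,\dots,\delta_h$ be equations for its branches. Define $\fB\to\fM\times\mathbb A^1$ on this chart as
\begin{equation}\label{chart}
\operatorname{Spec}\ \cO_{\fM}[\varepsilon][w_1,\dots,w_h]\big/(\delta_1w_1-\varepsilon,\dots,\delta_hw_h-\varepsilon).
\end{equation}
Up to a smooth factor, this is a fiber product over $\mathbb A^1$ of the families $\delta w=\varepsilon$. So it is flat over $\mathbb A^1$ with reduced fibers. Its coordinate ring is therefore the subalgebra of $\cO_{\fM\setminus\Delta}[\varepsilon]$ generated over $\cO_{\fM}[\varepsilon]$ by the $\varepsilon/\delta_j$. This description involves no choices, so the charts glue.

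The fiber over $\varepsilon=1$ is $\fM\setminus\Delta$. Along $\delta_j=0$, the coordinate $w_j$ is intrinsically a vector in the conormal line of that branch. This line is the tensor product of the two cotangent lines at the node.

Let $\fB^{(r)}$ parametrize curves in $\fM$ with an ordered choice of $r$ critical tails and such a vector $w$ at each of them. Setting $w=0$ at the other critical tails gives a finite map $\nu_r$ to the fiber $\fB_0$. The components of $\varepsilon=0$ in \eqref{chart} are given by choosing $\delta_j=0$ or $w_j=0$ for each $j$. Hence
\begin{equation}\label{central}
[\fB_0]=\sum_{r\ge0}\frac1{r!}\,\nu_{r*}[\fB^{(r)}].
\end{equation}

\smallskip\noindent\emph{Step 2: the family.}
Let $\cM\to\fB$ parametrize quasimaps of class $\alpha$ whose lengths on components are the given weights, subject to two conditions:
\begin{itemize}
\item every base point has length at most $d$;
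\item if $\varepsilon=0$, every base point of length $d$ lies on a critical tail with $w\ne0$.
\end{itemize}
These conditions are open. For the second, note that where $w_j$ is a unit, $\varepsilon=0$ forces $\delta_j=0$, so the tail persists. Automorphism groups are finite as in Lemma \ref{proper}. The only new components are critical tails with a base point of length $d$, and their scaling is fixed by $w\ne0$.

The fiber of $\cM$ over any $\varepsilon\ne0$ is $\cQ^d_n(\alpha)$. Put $\cM^{(r)}=\cM\times_{\fB}\fB^{(r)}$. Cut off the $r$ chosen tails and mark the attaching points. What remains is a $(d-1)$-stable quasimap, and gluing reverses this operation. Therefore
\begin{equation}\label{pieces}
\cM^{(r)}=\coprod\ \cQ^{d-1}_{n+r}(\alpha_0)\times_{(X\times B\CC^*)^r}\prod_{i=1}^r[P(\alpha_i)/\CC^*],
\end{equation}
with the union over the decompositions in the statement. In the $i$th factor, $\st^{-1}$ is identified with the cotangent line at marking $n+i$. By Lemmas \ref{proper} and \ref{tailproper}, $\cM^{(r)}$ is proper.

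\smallskip\noindent\emph{Step 3: $\cM$ is proper over $\mathbb A^1$.}
Take a $\mathbb K$-point with $\varepsilon\in R$. If $\varepsilon=0$, choose the critical tails with $w\ne0$ over $\mathbb K$. This lifts the point, and any extension of it, to some $\cM^{(r)}$. So there is a unique extension. If $|\varepsilon|=1$, apply Lemma \ref{proper}.

Suppose $0<|\varepsilon|<1$. Contracting the critical tails of any limit gives the unique $d$-stable limit. So a limit in $\cM$ must come from the $d$-stable one by inserting one tail at each base point $y$ of length $d$.

Normalize the open disc of $y$ to have radius $1$. Let $\rho<1$ be the radius of the smallest disc containing its atoms. The inserted tail is given by a disc containing these atoms, of some radius $\varrho$ with $\rho\le\varrho<1$. Its node has $|\delta|=\varrho$. Now $w=\varepsilon/\delta$ lies in $R$ exactly when $\varrho\ge|\varepsilon|$, and is a unit exactly when $\varrho=|\varepsilon|$. The tail has a base point of length $d$ exactly when $\varrho>\rho$. The conditions of Step 2 hold for precisely one radius,
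$$\varrho=\max(\rho,|\varepsilon|).$$
This proves existence and uniqueness of the limit.

\smallskip\noindent\emph{Step 4: virtual classes.}
The relative obstruction theory defines a virtual pullback from $\fB$ to $\cM$. It commutes with restriction to fibers and with the finite pushforwards $\nu_{r*}$ \cite{Man}. The classes $\kappa$, $\psi_i$ and $\ev_i^*a_i$ are defined on all of $\cM$. By properness, the integrals over the fibers at $1$ and $0$ agree. The first is the left side of the proposition.

By \eqref{central}, the second is the sum of the integrals over $[\cM^{(r)}]^{\vir}/r!$. Apply the gluing rule and the additivity of $\kappa$ to \eqref{pieces}. Integration along the $i$th tail factor inserts $\mu_{\alpha_i}(z)$ at marking $n+i$, with $z=-\psi_{n+i}$. This gives the right side.
\end{proof}

\subsection{Localization}

Define a series with values in $H$ by
$$\sI=\sum_\alpha\bq^\alpha\,\sI_\alpha
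=\sum_\sigma\bq^{\alpha(\sigma)}\,p_*\Big(e^{\gamma(\cE_\sigma)/z}N_\sigma\cap[\sigma]\Big).$$
Then $\sI_0=e^{\gamma/z}$ and $\sV a=z\,\partial_a\sI$, where $\partial_a$ is the derivative in $\gamma$. Let $\phi_i$ and $\phi^i$ be dual bases of $H$.

\begin{prop}\label{loc}
For $\alpha\ne0$,
$$z\,e^{-\gamma/z}\,\sI_\alpha=\mu_\alpha(z)+
\sum_i\Big\langle\frac{\phi_i}{z-\psi}\Big\rangle^{\ell(\alpha)-1}_\alpha\phi^i.$$
\end{prop}

\begin{proof}
We compute $\mu_\alpha$ by virtual localization \cite{GP,CKL}. The locus $w=0$ is fixed, and its virtual normal bundle is a line with Chern class $\psi-z$. It contributes the negative of the last term. It remains to show that the fixed locus with $w\ne0$ contributes the left side.

Let $V$ be the scheme of quasimaps of class $\alpha$ from a fixed $(\PP^1,\infty)$. The locus $w\ne0$ is the quotient of $V$ by the free action of translations. The group $\CC^*$ acts through $\PP^1$, with tangent character $\st^{-1}$ at $\infty$ and $\st$ at $0$. Translations have character $\st$. Over the fixed locus, the torsor $V\to V/\mathbb G_a$ therefore has a unique fixed section. So the fixed locus is $V^{\CC^*}$, and passing to the quotient multiplies its contribution by $z$.

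Over $\mathbb A^1$, a fixed ideal has the form $\bigoplus_{i\ge0}I_i\,x^i$, where
$$I_0\subset I_1\subset\dots\subset I_{r-1}\subsetneq I_r=I_{r+1}=\cdots$$
are nonzero ideals on $S$ and $I_r\in X$. The same description holds in families. Each $I_i$ is the ideal of a divisor times an ideal of finite colength $n_i$. Let $\beta_i$ be the classes of the successive differences of these divisors. Then $V^{\CC^*}$ is the disjoint union of the nested Hilbert schemes $F_\sigma\subset Y_\sigma$. The class of the quasimap is the sum of the classes of the $I_r/I_i$, which is \eqref{degree}.

The ideal restricts to $\cE_\sigma$ at $0$ and to $I_r$ at $\infty$. Localization on $\PP^1$ gives
$$\kappa=\frac{\gamma(\cE_\sigma)-p^*\gamma}{z},\qquad
R\pi_*\mathcal T=p^*T_X-\sum_{i,j}\sR(G_i,G_j)\,\frac{\st^{\,i-j}-1}{1-\st^{-1}}.$$
The moving part of the second class is
$$\sum_{i<j}\Big(\sR(G_i,G_j)\sum_{l=1}^{j-i-1}\st^{-l}-\sR(G_j,G_i)\sum_{l=1}^{j-i}\st^{\,l}\Big),$$
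and its inverse Euler class is $N_\sigma$. The fixed part is
\begin{equation}\label{fixed}
p^*T_X+\sum_{i<j}\sR(G_i,G_j)=\sR(\cO,\cO)-\sum_{i=0}^r\sR(I_i,I_i)+\sum_{i=1}^r\sR(I_{i-1},I_i).
\end{equation}

We now use the theorem of Gholampour and Thomas \cite{GT}. For any smooth projective surface, $F_\sigma$ has a perfect obstruction theory with virtual tangent class \eqref{fixed}, and its virtual class pushes forward to the class $[\sigma]$ of \eqref{cycle}. On a projective scheme, a virtual class depends only on the $K$-theory class of the obstruction theory \cite{Sie}. So their class is our fixed virtual class, and the contribution is $z\,e^{-\gamma/z}\sI_\alpha$.
\end{proof}

As a check, take $S=\PP^2$, $m=1$ and $\alpha=(\text{line},0)$. There is one type, and $Y_\sigma$ is the product of the plane and the dual plane. If $\xi$ and $h$ are their hyperplane classes, then at $\gamma=0$
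$$\sI_\alpha=p_*\,\frac{\xi+h}{z(z+2\xi-h)}=\frac1{(z+\xi)^3}.$$
This is the degree one term of the $J$-function of $\PP^2$.

\section{Operator calculations}

\subsection{Summing over walls}

Put $\mu=\sum_{\alpha\ne0}\bq^\alpha\mu_\alpha$. Apply Proposition \ref{wall} to the bracket in Proposition \ref{loc}, successively for $d=\ell(\alpha)-1,\dots,1$. Every decomposition of $\alpha$ occurs, except the unstable one with $r=1$ and $\alpha_0=0$. Summing over $\alpha$ gives
\begin{equation}\label{twisted}
z\,e^{-\gamma/z}\,\sI=z+\mu(z)+\sum_{\alpha,r,i}\frac{\bq^\alpha}{r!}
\Big\langle\frac{\phi_i}{z-\psi},\mu(-\psi)^{\otimes r}\Big\rangle^{0}_\alpha\phi^i.
\end{equation}
These are integrals over spaces of stable maps, but they still contain $e^\kappa$.

\subsection{Removing the twist}

Let $t(z)$ be a series in $\gamma$ and $\bq$ without constant term, with coefficients in $H[z]$. Define
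$$\mathcal J(t)=z+t(z)+\sum_{\alpha,r,i}\frac{\bq^\alpha}{r!}
\Big\langle\frac{\phi_i}{z-\psi},t(-\psi)^{\otimes r}\Big\rangle^X_\alpha\phi^i.$$

\begin{prop}\label{cone}
We have $z\,\sI=\mathcal J(t)$ for $t=\gamma+[e^{\gamma/z}\mu(z)]_+$.
\end{prop}

\begin{proof}
The map forgetting the last marking of a stable map is the universal curve. The class $\kappa$ is pulled back along it. The class $\psi_i^k$ differs from its pullback by the pushforward of $\psi_i^{k-1}$ along the $i$th section. So forgetting an insertion $\gamma$ gives one term with an extra factor $\kappa$, and for each $i$ a term with $a_i$ replaced by $[\gamma a_i/\psi]_+$. Iterating, we obtain
\begin{equation}\label{forget}
\sum_{j\ge0}\frac1{j!}\langle a_1,\dots,a_n,\gamma^{\otimes j}\rangle^X_\alpha
=\big\langle[e^{\gamma/\psi}a_1]_+,\dots,[e^{\gamma/\psi}a_n]_+\big\rangle^0_\alpha
\end{equation}
whenever $\alpha\ne0$ or $n\ge3$. Here $[\ ]_+$ refers to powers of $\psi$.

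Write $t=\gamma+\nu$. Then
$$[e^{-\gamma/z}\nu(z)]_+=\mu(z),\qquad
\Big[\frac{e^{\gamma/\psi}}{z-\psi}\Big]_+=\frac{e^{\gamma/z}}{z-\psi}.$$
By \eqref{forget}, the terms of $\mathcal J(t)$ with $\alpha\ne0$ or with at least two insertions $\nu$ add up to $e^{\gamma/z}$ times the sum in \eqref{twisted}.

The remaining terms have $\alpha=0$. We use $\int_{\overline M_{0,j+2}}\psi_1^{j-1-k}\psi_2^k=\binom{j-1}{k}$. The terms with no insertion $\nu$ give $[ze^{\gamma/z}]_-$. In the terms with one, a monomial $cz^k$ of $\nu$ contributes
$$\sum_{j>k}(-1)^k\binom{j-1}{k}\frac{c\,\gamma^j}{j!}\,z^{k-j}
=\Big[e^{\gamma/z}\,[e^{-\gamma/z}cz^k]_+\Big]_-,$$
because $\sum_{i\le k}(-1)^i\binom ji=(-1)^k\binom{j-1}{k}$. These terms add up to $[e^{\gamma/z}\mu]_-$. Finally, $z+t=[e^{\gamma/z}(z+\mu)]_+$. Thus $\mathcal J(t)$ is $e^{\gamma/z}$ times the right side of \eqref{twisted}.
\end{proof}

\section{Proofs of main results}

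\subsection{Proof of Theorem \ref{main}}

Define
$$\Psi(\tau)a=a+\sum_{\alpha,n,i}\frac{\bq^\alpha}{n!}
\Big\langle\frac{\phi_i}{z-\psi},a,\tau^{\otimes n}\Big\rangle^X_\alpha\phi^i
=a+\frac{\Theta(\tau)a}{z}+O(z^{-2}).$$
We use the description of the tangent spaces to Givental's cone \cite{CG,Gi}. It says that for every $t$ there is a point $\tau$, independent of $z$, such that all derivatives of $\mathcal J$ at $t$ lie in $\Psi(\tau)H[z]$. Here $\tau$ has no constant term, and $H[z]$ is completed in $\gamma$ and $\bq$.

Take $t$ as in Proposition \ref{cone}. Then $\sV a=\partial_a(z\sI)$ is such a derivative. So $\Phi=\Psi(\tau)^{-1}$ satisfies
$$\Phi=\mathrm{Id}-\frac{\Theta(\tau)}z+O(z^{-2}),\qquad[\Phi\sV]_-=0.$$
Substituting $\sV=\mathrm{Id}+\sA$ gives $\Phi=\mathrm{Id}-[\Phi\sA]_-$. Since $\sA$ has no constant term in $\gamma$ and $\bq$, we can iterate:
$$\Phi=\mathrm{Id}-[\sA]_-+\big[[\sA]_-\sA\big]_--\cdots.$$
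Hence $\Theta(\tau)=\Res(\Phi\sA)=\Omega(\gamma)$. Applying both sides to $1$ gives $\tau=\Omega(\gamma)1$.

Modulo the $\bq^\alpha$ with $\alpha\ne0$, we have $\sV=e^{\gamma/z}$, so $\Phi=e^{-\gamma/z}$ and $\tau=\gamma$. The change of variables is therefore invertible. Successive terms of the iteration differ by products of an increasing number of such monomials. So the coefficient of $\bq^\alpha$ stabilizes after $\ell(\alpha)$ steps. \qed

\subsection{Proof of Corollary \ref{inv}}

Integrals of polynomials in the classes $\int_S\ch_j(\cI)\eta$ over $\Hb_n(S)$ depend only on the oriented ring $H^*(S,\QQ)$ and $K$ \cite{LQW2}. These classes generate. By Poincar\'e duality, matching them gives isometric ring isomorphisms $H^*(\Hb_n(S))\cong H^*(\Hb_n(S'))$. Choose corresponding bases and polynomial expressions.

By Grothendieck--Riemann--Roch, each matrix entry of \eqref{vertex} is the integral of a universal polynomial in the K\"unneth components of $\ch(\cI_i)$ and $c_1(\cO(\cD_i))$. It is thus a sum of products of the integrals above and Seiberg--Witten invariants. So the two operators $\sV$ agree, and Theorem \ref{main} applies. \qed

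\subsection{Proof of Corollary \ref{gentype}}

For these surfaces the Seiberg--Witten invariants vanish unless $\beta$ is $0$ or $K$. Moreover $[\Div_K]^{\vir}$ is a zero-cycle of degree $(-1)^\chi$ \cite{DKO,CK}. This gives the first statement of (i). The proof of Corollary \ref{inv} now needs only an isomorphism of oriented rational cohomology rings preserving $K$.

If $b_1=0$, the signature of the intersection form is determined by $K^2$ and $\chi$. The form is indefinite, since $b^-=10\chi-K^2-1>0$ by the Bogomolov--Miyaoka--Yau inequality. Indefinite unimodular forms of equal rank and signature are rationally isometric. Witt's theorem lets us match the canonical classes. This proves (i).

For (ii), a contributing type with $\beta=K$ has $\beta_1=K$ and all other $\beta_i=0$. Its exponent of $q$ is
$$k=n_0-m-K^2+\sum_{i=1}^{r-1}(n_i-m).$$
The minimum $k_0=-m-K^2$ is attained only by $\sigma=(0,m;K)$. The class $(K,k_0)$ is indecomposable in the monoid generated by contributing classes. So the coefficient of $s^Kq^{k_0}$ in $\Omega(0)$ is the residue of this one term. For it,
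$$[\sigma]=(-1)^\chi c_m(\omega^{[m]}),\qquad G_0=\omega^{-1},\qquad G_1=\cI-\omega^{-1}.$$
Riemann--Roch and Serre duality give $\sR(G_1,G_0)=\cO^{\oplus K^2}-((\omega^2)^{[m]})^\vee$. Thus the residue is $\Gamma$. The same coefficient of $\gamma_0$ is $-\Gamma(1)$, and the class zero part of $\Omega(\gamma)$ is cup product by $\gamma$. This proves (ii).

For (iii), let $a=-\int_S\ch_2(\cI)K$, and include $1$ and $a$ in our basis with these expressions. The divisor $a$ has degree $K^2$ on our curves, and $a(\cE_\sigma)=a+K^2z$. Let $s_j$ be the components of $c(((\omega^2)^{[m]})^\vee)^{-1}$. By (ii) and the divisor equation, the required number is
$$\frac{(-1)^\chi}{K^2}\int_Xc_m(\omega^{[m]})\,a\,s_{m-1}.$$

We evaluate the integral on any surface with a smooth connected canonical curve $C$, of genus $g=K^2+1$. Then $c_m(\omega^{[m]})$ is the class of the symmetric product $C^{(m)}$. Let $x$ and $\theta$ be the usual point and theta classes on it. By \cite[Chapter VIII]{ACGH},
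$$a|_{C^{(m)}}=K^2x,\qquad \sum_js_j|_{C^{(m)}}=(1+x)^{g-m-1}e^{\theta/(1+x)},\qquad
\int x^{m-j}\frac{\theta^j}{j!}=\binom gj.$$
Hence
$$\int_Xc_m(\omega^{[m]})\,a\,s_{m-1}=K^2\sum_{j=0}^{m-1}\binom gj\binom{g-m-1-j}{m-1-j}.$$
The left side is a universal polynomial in $K^2$ and $c_2(S)$ \cite{EGL}. The Chern numbers of complete intersections of general type are Zariski dense in the plane. So the identity holds for every surface, with $g=K^2+1$. For $g=2m-2$ only the last two terms survive, and the sum is
$$\binom{2m-2}{m-1}-\binom{2m-2}{m-2}=\frac1m\binom{2m-2}{m-1}.\qquad\qed$$

\section{Further directions}

\subsection{Summation in $q$}

For $\An$, the theorem of \cite{MO} sums our expression to logarithms with coefficients in $\widehat{\mathfrak{gl}}(n+1)$, and the divisor operators are rational functions. We have not derived that summation from \eqref{vertex}. Nor do we prove, for general $S$, that the coefficient of $s^\beta$ in a three-point function is rational in $q$.

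\subsection{Higher genus and reduced invariants}

Proposition \ref{loc} uses the torus action on a rational curve, and our results concern genus $0$ only. For $K3$ and abelian surfaces the ordinary invariants of nonzero class vanish, and the invariants of interest are the reduced ones. Treating them by this method would require a reduced version of Proposition \ref{wall}.

\end{document}
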